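# The smallest Schmidt eigenvalue in random quantum circuits of polynomial depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Schmidt eigenvalues of a Haar random bipartite state form a Wishart-Laguerre ensemble with fixed trace, whose smallest eigenvalue is known exactly. Such a state has exponentially many random parameters and cannot be prepared efficiently. We prove that the same microscopic law holds for the output of a brickwork circuit on $n$ qubits whose depth is polynomial in $n$. For two subsystems of dimension $N=2^{n/2}$, the variable $N^3\lambda_{\min}$ converges to a standard exponential, and the lower end of the spectrum converges to the Bessel process. The matrix in question has only a polylogarithmic number of random parameters in terms of $N$. The result also holds for a typical fixed circuit in which only polynomially many rotation angles fluctuate slightly. Our method is an induction on scales for chord diagrams that compare a change of the angles with a Ginibre perturbation.

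## 1. Introduction

Random covariance matrices entered statistics with Wishart [1], and they reappear in quantum theory whenever a pure state is shared by two systems. If both have dimension $N$, the amplitudes form an $N\times N$ matrix $\Psi$. The eigenvalues $\lambda_1\le\dots\le\lambda_N$ of $\Psi\Psi^\dagger$ are the Schmidt eigenvalues. For a Haar random state they form the fixed-trace Wishart-Laguerre (FTWL) ensemble [2, 3].

In this ensemble $\mathrm{Prob}[\lambda_1>x]=(1-Nx)^{N^2-1}$ [4]. On the microscopic scale $N^{-3}$ the trace constraint drops out [5, 6]. The points $N^3\lambda_i$ converge to the *Bessel process*, the determinantal process on $[0,\infty)$ with kernel
$$\int_0^1J_0(2\sqrt{ux})\,J_0(2\sqrt{uy})\,du .\tag{1.1}$$
Akemann and Vivo [6] identified the limiting laws of $\lambda_1$ with the Bessel determinants and Pfaffians known from the QCD Dirac spectrum.

These laws serve as a benchmark for states produced by generic quantum dynamics. However, a Haar state of $n$ qubits has about $2^n$ parameters, while a circuit of polynomial size has polynomially many. We show that the benchmark is nevertheless correct down to the smallest eigenvalue. Throughout, $n$ is even, $N=2^{n/2}$, and the two subsystems are any fixed complementary sets of $n/2$ qubits.

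Our results come in two parts. The first concerns brickwork circuits, in which independent Haar $SU(4)$ gates act on the even and odd bonds of a ring in alternating layers.

**Theorem 1.** *There is an absolute constant $C_1$ such that, for a brickwork circuit of depth at least $n^{C_1}$ applied to $|0\rangle^{\otimes n}$, the points $N^3\lambda_i$ converge in distribution to the Bessel process as $n\to\infty$. In particular*
$$\mathrm{Prob}[N^3\lambda_1>x]\to e^{-x}\qquad(x\ge0).$$

The second part allows any geometry and gate set. Call a random unitary a *$T$-design* if every monomial of degree $(k,k)$, $k\le T$, in its entries and their conjugates has its Haar expectation up to an error $e^{-T^2}$. Let $Z$ be the Pauli matrix on the first qubit.

**Theorem 2.** *There is an absolute integer $C_2$ with the following property. Let $m=T=n^{C_2}$, let $V_0,\dots,V_m$ be independent $T$-designs, and let $\theta_1,\dots,\theta_m$ be independent centred Gaussians of variance $1/m$, independent of the $V_i$. Then the conclusions of Theorem 1 hold for*
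$$\psi(\theta)=V_me^{i\theta_mZ}V_{m-1}\cdots e^{i\theta_1Z}V_0|0\rangle^{\otimes n}.$$
*They also hold, in probability, conditionally on $V_0,\dots,V_m$.*

The closest earlier results are the following.

- **Hard-edge universality.** Edelman's Gaussian law [7] was extended to independent entries by Tao and Vu [8]. Che and Lopatto [9] treated sparse matrices, weakly correlated matrices and sums of invariant matrices. In all these models the number of random parameters is at least a power of $N$.
- **Entanglement spectra of circuits.** Random matrix level statistics have been observed numerically, for example in [10, 11, 12].
- **Designs.** Local random circuits match Haar moments of polynomial order at polynomial depth [13, 14]. This gives the macroscopic Schmidt density. It was recently used to obtain the Porter-Thomas law for a single amplitude [15, 16].

We know of no earlier proof of a hard-edge limit law for circuits of polynomial size.

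Moments of polynomial order cannot resolve single eigenvalues. We use them only at a scale $1/\mathrm{poly}(n)$, and then descend towards the scale $1/N$ in $O(n)$ steps. In each step the angles receive a smaller Gaussian increment, which we compare with the addition of a Ginibre matrix. The error is a series of chord diagrams, and two facts close the induction:

1. Diagrams of polynomial size control diagrams of every size, with a worse exponent.
2. A Ginibre perturbation contracts all diagrams outside a small family, and this restores the exponent.

Several ingredients are borrowed. Gaussian interpolation with crossing errors is used in [17]. We take the method of characteristics from [18], its use for products of resolvents from [19], and the fourth-moment form of Cauchy-Schwarz from the theory of quasirandomness [20]. The contour integral in Appendix B is of the type studied in [21, 22].

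Section 2 introduces the diagrams and the induction hypothesis. Section 3 carries out one change of scale at finite $N$. Section 4 starts the induction and takes the microscopic limit. Two calculations are deferred to the appendices.

## 2. Random circuits and chord diagrams

### 2.1 Circuits and their perturbations

Theorem 2 implies Theorem 1. By [14, Theorem 1.5], for $T\le c2^{n/2}$ a double layer $U$ of the brickwork circuit satisfies
$$\|\mathbb E\,U^{\otimes T}\otimes\bar U^{\otimes T}-\mathbb E_{\rm Haar}U^{\otimes T}\otimes\bar U^{\otimes T}\|\le1-c/(n^5\log n).$$
Hence $n^6T^2$ or more double layers form a $T$-design. Divide the circuit into $m+1$ such blocks. A rotation inserted between two blocks is absorbed by the next Haar gate.

We now prove Theorem 2. Let $X(\theta)$ be $\sqrt N$ times the amplitude matrix of $\psi(\theta)$. For a complex $N\times N$ matrix $Y$ put
$$H(\theta,Y)=\begin{pmatrix}0&X(\theta)+Y\\(X(\theta)+Y)^\dagger&0\end{pmatrix},\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},$$
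and write $G(z)=(H-z)^{-1}$ and $\langle\cdot\rangle=\mathrm{Tr}(\cdot)/2N$. The eigenvalues of $H(\theta,0)$ are $\pm\sqrt{N\lambda_i}$. Every $\theta$-derivative of $X$ has Hilbert-Schmidt norm $\|\cdot\|_2=\sqrt N$. The matrix $J$ anticommutes with $H$ and its derivatives. Thus $JG(z)=-G(-z)J$, and $\mathrm{Tr}\,Jf(H)=0$ for every $f$.

Let $W$ be a complex Ginibre matrix with $\mathbb E|W_{ij}|^2=1/N$. We use two sets of real coordinates. The set $I_1$ labels the $\sqrt m\,\theta_k$, and $I_0$ labels the real and imaginary parts of the entries of $\sqrt{2N}\,Y$. Put $\chi_a=1$ on $I_1$, $\chi_a=-1$ on $I_0$, and
$$\Delta_i=\tfrac12\sum_{a\in I_i}\partial_a^2,\qquad \mathcal D=\Delta_1-\Delta_0=\tfrac12\sum_a\chi_a\partial_a^2 .$$
A derivative of $H$ of order at least two vanishes if one of its indices is in $I_0$.

### 2.2 Chord diagrams

A *diagram* $\Gamma$ consists of circles, each carrying a cyclic sequence of vertices separated by *slots*. A vertex has $v\ge1$ legs, and is *multivalent* if $v\ge2$. All legs are paired by $p$ chords.

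To obtain the value $d_\Gamma$ at scale $\eta$, put $K=N\eta$ and give each chord an index in $I_0\cup I_1$. Then replace

- a vertex with indices $a_1,\dots,a_v$ by $\eta^{v/2-1}\partial_{a_1}\cdots\partial_{a_v}H$;
- a slot by a product of one or more factors $\eta G(z)$, each with its own spectral parameter;
- a circle by $K^{-1}\mathrm{Tr}$ of the resulting product, possibly with one factor $J$ inserted.

Multiply the circles and sum over the indices, with one sign $\chi_a$ for each chord.

We require that the slot of a circle with a single vertex contain at least two resolvents. The diagram is *simple* if all such slots have the form $(\eta G(z))^2$ and all other slots the form $\eta G(z)$. *Empty* circles, without vertices, are allowed only where stated.

A *tadpole* is a circle with one leg. A *bubble* is a circle with two vertices of one leg each. Let $\tau(\Gamma)$ count the tadpoles, and let $h^*(\Gamma)$ count the legs on circles that are neither tadpoles nor bubbles.

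An *average of mass $M$* is a linear combination or integral whose coefficients have total variation at most $M$. Products and complex conjugates of diagrams are again diagrams, up to sign. We use four further rules.

**(a) Scaling.** A simple circle with $h$ legs carries the factor $\eta^{h/2-1}$, or $\eta^{h/2}$ if it has one vertex. So a simple diagram depends on the scale through $\eta^\kappa$, where
$$\kappa\ge h^*/6+\tau/2 .\tag{2.1}$$
Bubbles contribute zero to $\kappa$.

**(b) Differentiation.** $\eta\,\mathcal Dd_\Gamma$ is a sum of diagrams with one more chord and coefficients $\pm\frac12$. Each new leg either forms a new vertex inside a slot or is added to an old vertex.

**(c) Ginibre chords.** A *Ginibre chord* is summed over $I_0$ only, without sign. It vanishes at a multivalent vertex. Otherwise it is evaluated by
$$\sum_{a\in I_0}\partial_aH\,U\,\partial_aH=\langle U\rangle-J\langle JU\rangle,\qquad\sum_{a\in I_0}\mathrm{Tr}(U\partial_aH)\,\mathrm{Tr}(U'\partial_aH)=\langle UU'\rangle-\langle JUJU'\rangle .$$
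Thus it either *splits* a circle, with mass $1$, or *merges* two circles, with mass $K^{-2}$. Factors $J$ are moved together by reflecting parameters $z\to-z$. Empty circles may appear. The requirement on one-vertex circles is preserved.

An *unsigned* chord, summed over all indices without $\chi_a$, equals an ordinary chord plus twice a Ginibre chord.

**(d) Trivial bound.** If $\eta\in[1/N,1]$ and all $|\mathrm{Im}\,z|\ge1/N$, a diagram with at most $q$ chords and $q$ resolvents is bounded by $N^{Cq}$.

### 2.3 Scales and the induction hypothesis

Let $A$ be a large constant, fixed in Lemma 4, and let $B=10A$. The letters $C,c$ denote constants that depend at most on $A$, and $n$ is large. Define
$$\mathbb B(y,w)=\{z:\ |\mathrm{Re}\,z|\le w,\ y\le|\mathrm{Im}\,z|\le N+w\},\qquad\mathbb D_\eta=\mathbb B(2\eta,B\eta).$$
Let $m_{\rm sc}$ be the Stieltjes transform of the semicircle law on $[-2,2]$, and put $\omega(z)=m_{\rm sc}(i\,\mathrm{Im}\,z)$. This function is purely imaginary, bounded by $1$ and Lipschitz in each half-plane. Near the origin it is close to $i\,\mathrm{sgn}\,\mathrm{Im}\,z$.

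Choose integers $1\ll b_1\ll b_2\ll b_3\ll b_4\ll b_5$ in this order, and set
$$R=n^{b_5},\quad\varepsilon=R^{-b_1},\quad\delta_\infty=R^{-b_2},\quad K_*=R^{b_3},\quad\delta_0=R^{-b_4}.$$
Put $\beta=1/(100b_4)$ and $\gamma=\beta/40$. For $0\le i\le k_0=(b_4-b_2)/\gamma$ let
$$\delta_i=\delta_0R^{\gamma i},\qquad P_i=n^{4+3i},$$
so that $\delta_{k_0}=\delta_\infty$. The symbol $\mathcal L$ stands for a power of $n$ whose exponent does not depend on $b_5$. We take $b_5$ so large that every $\mathcal L$ below is at most $R^{\gamma/10}$. Finally let $\eta_0=\delta_0^{20}$ and $\eta_j=\eta_0R^{-j}$. The exponent $C_2$ is chosen last. Only indices $j<n$ will occur.

**Definition.** The point $\theta$ is *$j$-good* if the following hold at $(\theta,0)$, at scale $\eta_j$, for all parameters in $\mathbb D_{\eta_j}$.

- **(G1)** $|\langle G(z)\rangle-\omega(z)|\le(j+1)\varepsilon/n$.
- **(G2)** $|d_\Gamma|\le\delta_i^{\,p}R^{-\tau(\Gamma)/20}$ whenever $i<k_0$ and $\Gamma$ has $p\le P_i$ chords.
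- **(G3)** $|d_\Gamma|\le(j+1)\delta_0^{\,p}R^{-1/11}$ whenever $\Gamma$ is simple, consists of bubbles and has $p\le2$ chords.

With $\mu=\delta_0R^{-1/24}$, the bound in (G3) is at most $\mu^p$.

## 3. Changing the scale at finite $N$

In this section $\theta$ is $j$-good, $\eta=\eta_j$ and $K=N\eta\ge K_*$. Let $D(p)$ be the supremum of $|d_\Gamma|$ at $(\theta,0)$, over diagrams with $p$ chords and parameters in $\mathbb D_\eta$. We set $D(0)=1$. Empty circles are bounded by $C$, by (G1) and the identity $GG^\dagger=\mathrm{Im}\,G/\mathrm{Im}\,z$.

We shall cut slots with the positive weight
$$\Omega=\eta\int_{2\eta}^N\mathrm{Im}\,G(iy)\,\frac{dy}y .$$
It is an average of simple slots with mass $Cn$, and it commutes with $J$. Since $\|H(\theta,0)\|\le\sqrt N$, it is comparable to $\eta(|H|+\eta)^{-1}$. Hence every slot equals $\Omega^{1/2}U\Omega^{1/2}$ with $\|U\|\le C$.

### 3.1 Large diagrams from small ones

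**Lemma 1.** *For all $p\ge1$ we have $D(p)\le(\delta_\infty/R)^p$.*

*Proof.* Put $\delta=\max(\delta_0,1/K)$ and write $K=\delta^{-L_0}$, so that $1\le L_0\le n$. We know that $D(p)\le\delta^p$ for $p\le n^4$. We prove $D(p)\le(n^C\delta^c)^p$ for all $p$, which suffices because $\delta\le1/K_*$. Factors $n^C$ per leg are suppressed below. Set $\alpha=10^{-6}$, $B_1=10^{16}$ and $L=\lceil B_1L_0\rceil$.

*Cutting.* Go round each circle, ending an arc whenever it has collected at least $L$ legs. Add the leftover to the last arc. If at least two arcs result, cut the slots between them, give one factor $\Omega^{1/2}$ to each side, and discard the circle's factor $1/K$. Otherwise leave the circle closed.

Arcs and closed circles are called *nodes*. A node has fewer than $2L$ legs apart from those of one vertex. Call it *big* if it has more than $4L$ legs. More than half of them then lie on a multivalent vertex.

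After its internal chords are summed, a node is a tensor. Its indices are its external legs and, for an arc, two matrix indices. Order the nodes in any way. Each becomes a linear map from the indices it shares with earlier nodes to those it shares with later nodes. The diagram is a composition of these maps, the signs $\chi_a$ and the matrices $U$. So it is bounded by the product of the operator norms of the nodes. We need three estimates for these norms.

*(i)* Call a leg *paid* if it lies on an internal chord or a multivalent vertex. A closed node with $h'$ paid legs has Hilbert-Schmidt norm at most $\delta^{h'/2}$, and an arc has norm at most $K^{1/2}\delta^{h'/2}$.

Indeed, the squared norm is the node glued to its mirror image by unsigned chords, times $K$ for an arc. After expansion by rule (c), every term has at least $h'$ ordinary chords. This proves the claim for nodes with at most $n^3$ legs. A node with $h>n^3$ legs has a vertex with $v\ge h-2L$, and its norm is trivially at most $N^{CL}\eta^{v/2-1}\le\delta^h$.

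The estimate also holds for two nodes that are not big, contracted into one, with a factor $K^{1/2}$ per arc.

*(ii)* A closed node with $h$ legs has norm at most $\delta^{h/(8B_1)}$. For a big node this follows from (i). Otherwise each term of the squared norm either has $h$ ordinary chords, or has a Ginibre chord merging the two copies. The latter gives $K^{-2}\le\delta^{h/(4B_1)}$.

*(iii)* Call a block of consecutive legs *mixed* if at least $\alpha L$ of them lead to earlier nodes and at least $\alpha L$ lead to later nodes. An arc $\mathcal T$ that is not big and contains $s$ disjoint mixed blocks satisfies $\|\mathcal T\|\le K^{(3-s)/4}$.

To see this, use $\|\mathcal T\|^4\le\mathrm{Tr}(\mathcal T\mathcal T^\dagger)^2$. The right side consists of four copies of the arc. At each incoming leg, unsigned chords join them as $(12)(34)$. At each outgoing leg they are joined as $(23)(41)$. Expand by rule (c). Each term has the prefactor $K^\phi$, where $\phi$ is the final number of circles minus the number of Ginibre chords.

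A block with at least $\alpha L$ ordinary chords contributes $\delta^{\alpha L}\le1/K$. Each of the remaining $s'$ blocks has an incoming leg and an outgoing leg whose chords are all Ginibre chords. Select one such leg from each block, alternately incoming and outgoing, and evaluate these $2s'$ chords first. Between consecutive selected legs the four strands close into a single circle. At each end they form at most two circles. So at this stage $\phi\le(s'-1)+4-2s'=3-s'$. A further Ginibre chord adds at most one circle and cannot increase $\phi$. This proves (iii).

*Choice of estimate.* Let $h_o$ be the number of legs on arcs. There are at most $h_o/L$ arcs, so the positive powers of $K$ above cost at most $K^{h_o/L}\le\delta^{-h_o/B_1}$. If the closed nodes carry at least $16h_o$ legs, (ii) finishes the proof.

Otherwise $h_o\ge p/9$, and it suffices to gain a factor $K^{-2h_o/L}$. If at least $\alpha^2h_o$ legs lie on multivalent vertices, (i) gives this gain. Assume not. Then the big nodes carry at most $2\alpha^2h_o$ legs. Hence at least $h_o/(8L)$ arcs are not big and send fewer than $\alpha L$ legs to big nodes.

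Call such an arc *heavy* if at least $\alpha L$ of its legs lead to a single node, its *partner*, which may be the arc itself. Call it *light* otherwise.

Suppose at least half of these arcs are heavy. A node that is not big is the partner of at most $4/\alpha$ arcs. A greedy choice therefore gives $\alpha h_o/(160L)$ disjoint pairs of an arc and its partner. Contract each pair. By (i) we gain $\delta^{\alpha^2h_o/320}$, which is enough.

Suppose at least half are light. Each light arc contains at least $1/(200\alpha)$ disjoint blocks of $\lceil100\alpha L\rceil$ legs. Order the nodes by independent uniform labels in $[0,1]$. A block has $S\ge99\alpha L$ external legs. Given that the arc's own label lies in $[1/3,2/3]$, the number of incoming legs in the block has mean in $[S/3,2S/3]$ and variance at most $\alpha LS/4$. By Chebyshev's inequality, the block is mixed with overall probability at least $1/4$. Some order therefore gives at least $h_o/(12800\alpha L)$ mixed blocks, and (iii) supplies the gain. ∎

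Since $\tau\le2p$, Lemma 1 extends (G2) to $i=k_0$ and all $p$.

**Lemma 2.** *Let $i<k_0$, and let $\Gamma$ be simple with $p\le P_{i+1}$ chords. Then*
$$R^{-h^*(\Gamma)/6}|d_\Gamma|\le(\delta_iR^{-\gamma})^p .$$

*Proof.* Let $h=h^*+\tau$. If $h\ge\beta p$, then (G2) at level $i+1$ gives the bound $(\delta_{i+1}R^{-\beta/20})^p$, as required. Assume $h<\beta p$.

Let $\mathcal Z$ map the basis vector with index $a$ to the matrix $(K\eta)^{-1/2}\Omega^{1/2}\partial_aH\,\Omega^{1/2}$. As a matrix in its two indices, a bubble has the form $\mathcal Z^\dagger\mathcal U\mathcal Z$ with $\|\mathcal U\|\le C$. Put $\mathcal S=\mathcal Z\,\mathrm{diag}(\chi)\mathcal Z^\dagger$.

The quantity $\|\mathcal S\|_2^2$ is an average, of mass $n^C$, of diagrams with two bubbles. Hence $\|\mathcal S\|_2\le n^C\mu$ by (G3). Rule (c) and Lemma 1 give $\|\mathcal Z^\dagger\mathcal Z\|_2\le n^C$.

The $p-h/2$ bubbles of $\Gamma$ form cycles and at most $h/2$ chains. A cycle of $u$ bubbles is at most $(n^C\mu)^u$. This follows from (G3) for $u=1$, and from the bound on $\mathcal S$ for $u\ge2$. A chain of $u\ge1$ bubbles has Hilbert-Schmidt norm at most $n^{Cu}\mu^{u-1}$. Removing the chains and cycles leaves a tensor of Hilbert-Schmidt norm at most $C^p$, again by rule (c) and Lemma 1. Therefore
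$$|d_\Gamma|\le n^{Cp}\mu^{p-h}\le(n^C\mu^{1-\beta})^p\le(\delta_0R^{-1/40})^p .\qquad∎$$

### 3.2 Averages over a Ginibre perturbation

Put $\eta'=\eta/R$, $K'=N\eta'$ and $t=8\eta$. For $0\le\lambda\le t$, let $\mathbb E_\lambda$ be the expectation when each angle receives an independent Gaussian increment of variance $\lambda/m$, and $Y=\sqrt{t-\lambda}\,W$. Then
$$\frac d{d\lambda}\mathbb E_\lambda F=\mathbb E_\lambda\mathcal DF.\tag{3.1}$$
Thus $\mathbb E_0$ is a pure Ginibre average and $\mathbb E_t$ is a pure average over angles. Except in Lemma 4, we assume $K'\ge K_*$ for the rest of this section.

A *small factor* is an expression $\langle G(z)\rangle-\xi$, where $\xi$ is a constant with $|\xi-\omega(z)|\le2\varepsilon$.

**Lemma 3.** *Let $F$ be the product of $u$ small factors and a diagram $\Gamma$ at scale $\eta'$, with $p$ chords and at most two resolvents per slot. Let $\max(n,p+u)\le q\le R^5$, and let all parameters lie in $\mathbb B(\eta'/4,w)$, where $w\le B\eta/2$. Put $M=(q(1+w/\eta'))^C$.*

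*Up to an error $N^{-q}$, $\mathbb E_0F$ is a sum over $x,y\ge0$ of averages, of mass $M^{q+x+y}$, of terms*
$$(R/K')^{2y}\,R^{-\tau(\Gamma)/2-h^*(\Gamma^*)/6}\;d_{\Gamma^*}\;\Pi .\tag{3.2}$$
*Here $\Gamma^*$ is simple, has $p$ chords, and is evaluated at $(\theta,0)$ and scale $\eta$, with parameters in $\mathbb D_\eta$. The factor $\Pi$ is a product of at least $u+x-2y$ numbers, each of modulus at most $4\varepsilon$.*

Since $M\le R^C$, summing over $x$ and $y$ gives
$$|\mathbb E_0F|\le2M^qR^{-\tau(\Gamma)/2}\sup_{\Gamma^*}R^{-h^*(\Gamma^*)/6}|d_{\Gamma^*}|+N^{-q}.\tag{3.3}$$

*Proof.* Let $Y_s$ be a Ginibre Brownian motion, and run time backwards, $\sigma=t-s$. The vertices do not depend on $Y$. Move each parameter with the constant velocity $\omega(z)$ that it has when it is created. Normalise the diagrams at the running scale $\eta_\sigma=\eta'/8+\sigma/2$.

Before normalisation, the $\sigma$-derivative of $\mathbb EF$ is $\mathbb E(\sum\omega\,\partial_z-\Delta_0)F$. By rule (c),
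$$\Delta_0G=\langle G\rangle\partial_zG,\qquad\Delta_0G^2=\langle G\rangle\partial_zG^2+\langle G^2\rangle G^2 .$$
By Cauchy's formula, $\eta_\sigma\langle G^2\rangle$ is an average of small factors. So, for a simple diagram, the derivative consists of three kinds of *moves*, each with rate $d\sigma/\eta_\sigma$.

- A *drift* keeps the shape of the diagram and increases the number of small factors by one.
- A *split* joins two different slots of one circle. Both new circles contain vertices.
- A *merge* joins two circles, where small factors count as circles. It has mass $(N\eta_\sigma)^{-2}$ and removes at most two small factors.

At the start, and after each move, we return to simple diagrams by Appendix A, with margin $\rho=1/(100q^3)$. A new empty circle is written as an average of small factors and constants. We iterate Duhamel's formula. Let $x$ count the drifts and $y$ the merges, and stop a term when $x+y=q^3$.

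There are at most $2p$ vertices, so there are at most $2p+y$ splits. Thus there are at most $4q^3$ moves. After $i$ reductions the parameters lie in
$$\mathbb B\big(\eta'/4+0.9\sigma-i\rho\eta_\sigma,\ w+\sigma+i\rho\eta_\sigma\big).$$
In particular $|\mathrm{Im}\,z|\ge\eta_\sigma$, and at $\sigma=t$ they lie in $\mathbb D_\eta$. The parameter of a small factor moves by $O(t)\ll\varepsilon$, so its constant stays within $3\varepsilon$ of $\omega(z)$.

For one move, the choice of slots, the reduction and the time integral together have mass $(q(1+w/\eta'))^C$. This gives the stated total mass.

Between moves the normalisation contributes $(\eta_\sigma/\eta_{\sigma'})^\kappa$ for $\sigma<\sigma'$. Only a merge can increase $h^*$, by at most four, or decrease $\tau$, by at most two. So (2.1) gives, at all times,
$$\kappa\ge h^*(\Gamma^*)/6+\tau(\Gamma)/2-2y .$$
The ratio of the final and initial running scales lies between $R$ and $CR$. At $\sigma=t$, (G1) bounds each small factor by $4\varepsilon$. This proves (3.2) for the terms that reach $\sigma=t$.

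To bound the stopped terms, we show that at time $s$ and for $z$ in the running box,
$$\mathrm{Prob}\big[|\langle G_s(z)\rangle-\omega(z)|>CR\varepsilon\big]\le4e^{-c\varepsilon^2K'^2/R}.\tag{3.4}$$
Solve $\dot z_r=-\langle G_r(z_r)\rangle$ for $0\le r\le s$, starting from $z_0=z+s\omega(z)\in\mathbb D_\eta$. By Itô's formula, $\langle G_r(z_r)\rangle$ is a martingale. Its quadratic variation has rate at most $C|\mathrm{Im}\langle G_r\rangle|/(N^2|\mathrm{Im}\,z_r|^3)$.

Stop it when it has moved by $\varepsilon$. Until then $z_r$ stays within $3\varepsilon t$ of the segment from $z_0$ to $z$, and the quadratic variation is at most $CR/K'^2$. The exponential martingale inequality bounds the probability of stopping by the right side of (3.4). If it does not stop, $|z_s-z|\le3\varepsilon t$. We pass from $z_s$ to $z$ using $|\partial_z\langle G\rangle|\le|\mathrm{Im}\langle G\rangle/\mathrm{Im}\,z|$, which proves (3.4).

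The probability in (3.4) is less than $N^{-q^4}$, since $K'\ge K_*$. Together with rule (d), this bounds the stopped terms by $N^{Cq}(R^C\varepsilon)^{q^3}\le N^{-q}$. ∎

### 3.3 Averages over the angles

We wish to expand (3.1) in a Taylor series. The remainder is controlled at the larger scale $\eta_+=A\eta$, where the perturbation is weak.

**Lemma 4.** *Let $\Gamma$ be a diagram at scale $\eta$, possibly with empty circles, with $p\le r$ chords and at most $r\le R^5$ resolvents. Suppose its parameters lie in $\mathbb D_\eta$, at distance at least $\eta_+/2$ from the boundary, and satisfy $|\mathrm{Im}\,z|\ge\eta_+$. Then for $0\le\lambda\le t$,*
$$|\mathbb E_\lambda d_\Gamma|\le C^rn^{Cp}\sup_{s\ge0}R^{Cs}D(p+s)+N^{-r}.$$

*Proof.* Let $V$ be the change in $H$. First consider a term $E$ of the Neumann expansion of the resolvents, with $k\le R^{11}$ factors $V/\eta$ in total. Each of them comes with one additional unperturbed resolvent.

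The term $E$ is a polynomial in $Y$ and a trigonometric polynomial in the angles. Hence $\mathbb E_\lambda E=e^{\lambda\mathcal D}e^{t\Delta_0}E$, as a convergent series evaluated at $(\theta,0)$. At order $s$ in $\mathcal D$, the $2s$ new legs are placed on vertices or on factors $V$, in at most $(k+2p)^{2s}$ ways. The factors $V$ that receive no such leg must be paired by Ginibre chords. Each new chord carries a factor of at most $t/\eta=8$.

Let $C_0$ denote constants independent of $A$. The sum of $K^{-2\#\text{merges}}$ over these pairings is at most $C_0^k$. Indeed, with $\lfloor K\rfloor\ge k$ in place of $K$, this sum is the expectation of a product of normalised traces of powers of a GUE matrix of that size.

Evaluating the pairings creates at most $k/2$ new empty circles. An empty circle with $l$ resolvents is at most $C_0A^{1-l}$. There are at most $2(p+s)$ other slots. By Appendix A with $\rho=A/2$, such a slot with $l$ resolvents is an average of simple ones with mass $Cn(2/A)^l$. Therefore
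$$|\mathbb E_\lambda E|\le C_0^{r+k}A^{-k/2}\,n^{Cp}\sup_{s\ge0}R^{Cs}D(p+s).\tag{3.5}$$
Fix $A$ so that $C_0A^{-1/2}\le1/4$. There are at most $2^{r+k}$ terms with a given $k$, so the sum of (3.5) converges.

Expand each resolvent to order $l_0=rn^2$. The remainder of one resolvent has norm at most $(1+\|V\|/\eta)\,\|(GV)^{l_0}\eta G\|_2$. For $i\le r$, the $2i$-th power of the last norm is $K^i$ times an expression $E$ with $p=0$ and $k=2il_0$. By (3.5) and Lemma 1, its expectation is at most $(CN4^{-2l_0})^i$. The moments of $\|V\|$ of order $i\le 2r$ are at most $N^{Ci}$. By rule (d) and Cauchy-Schwarz, all remainders together contribute at most $N^{-r}$. ∎

**Lemma 5.** *Let $F$ be the product of $u$ small factors and a simple diagram at scale $\eta'$ with $p$ chords. Let $\max(n,p+u)\le q\le R$, and let the parameters lie in $\mathbb B(\eta'/2,2B\eta')$. Then*
$$\mathbb E_tF=\sum_{s\le qn}\frac{t^s}{s!}\,\mathbb E_0\mathcal D^sF+O(N^{-q}).$$
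*Here $t^s\mathcal D^sF$ is an average, of mass $(CR(q+s)^2)^s$, of expressions as in Lemma 3 with $p+s$ chords.*

*Proof.* The last statement is rule (b). Together with (3.3) and Lemma 1 it gives
$$|t^s\mathbb E_0\mathcal D^sF|\le R^{Cq-s}\qquad(s\le R^4).\tag{3.6}$$
This remains true for parameters in the wider box $\mathbb B(\eta'/4,B\eta/2)$.

For each parameter put $z_+=z+i\eta_+\,\mathrm{sgn}\,\mathrm{Im}\,z$. Form $\tilde F$ by replacing each $G(z)$ with
$$\tilde G(z)=\sum_{l<l_1}(z-z_+)^lG(z_+)^{l+1},\qquad l_1=Rqn^2 .$$
Then $G-\tilde G=f(H)$, where
$$f(x)=\frac1{x-z}\Big(\frac{z-z_+}{x-z_+}\Big)^{l_1}.$$
The circle $|x-z_+|=\eta_++\eta'/4$ encloses both poles and lies in the wider box. On it $|f|\le N^{-cqn}$. By Cauchy's formula, $G-\tilde G$ is an average of resolvents on this circle. The same holds for $G^2-\tilde G^2$ with squared resolvents, after an integration by parts, because its residues sum to zero.

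So $F-\tilde F$ is an average, of mass $N^{-cqn}$, of expressions to which (3.6) and rule (d) apply. We may therefore replace $F$ by $\tilde F$, both in $\mathbb E_tF$ and in all Taylor coefficients of order below $s_0=R^4$.

Now $\tilde F$ is an average, of mass $C^{s_0}$, of diagrams as in Lemma 4 with at most $s_0$ resolvents. By rule (b) and Lemmas 1 and 4, its Taylor remainder is at most
$$t^{s_0}\sup_\lambda|\mathbb E_\lambda\mathcal D^{s_0}\tilde F|\le(R^C\delta_\infty)^{s_0}\le N^{-q}.$$
By (3.6), the terms with $qn<s<s_0$ also sum to $O(N^{-q})$. ∎

### 3.4 The induction step

We first record how moment bounds become uniform bounds. Suppose that $\mathbb E|d_\Gamma|^{2n}\le\xi_\Gamma^{2n}$ for all simple diagrams at scale $\eta'$ with $p\le P_{k_0}$ chords and parameters in $\mathbb B(\eta'/2,2B\eta')$, where $\xi_\Gamma$ depends only on $p$ and $\tau$. Then, with probability at least $1-1/N$,
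$$|d_\Gamma|\le\mathcal L^p\xi_\Gamma\tag{3.7}$$
for all diagrams with $p\le P_{k_0}$ and parameters in $\mathbb D_{\eta'}$. The same statement holds for any smaller range of $p$.

Indeed, $d_\Gamma$ is analytic in at most $2p$ parameters. The submean inequality bounds the supremum of $|d_\Gamma|^{2n}$ on $\mathbb B(\eta',(B+1)\eta')$ by $(CN^2)^{2p}$ times its mean over the larger box. There are at most $(Cp)^{Cp}$ shapes. Markov's inequality gives (3.7) for simple diagrams, and Appendix A with $\rho=1$ gives the rest.

**Proposition 6.** *If $\theta$ is $j$-good and $N\eta_{j+1}\ge K_*$, then after independent Gaussian increments of variance $8\eta_j/m$ it is $(j+1)$-good with probability at least $1-C/N$.*

*Proof of (G2).* Fix $i<k_0$ and a simple $\Gamma$ with $p\le P_i$. Apply Lemma 5 to $F=|d_\Gamma|^{2n}$, with $q=2np$. The term of order $s\le qn$ has $q+s\le P_{i+1}$ chords and at least $2n\tau(\Gamma)-2s$ tadpoles.

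Use (3.3) with $w=2B\eta'$, so that $M=\mathcal L$, and then use Lemma 2. Up to a negligible error, the term is at most
$$(\mathcal LR)^s\,R^{s-n\tau(\Gamma)}\,(\mathcal L\delta_iR^{-\gamma})^{q+s}.$$
Summing over $s$ gives
$$\mathbb E_t|d_\Gamma|^{2n}\le\big[(\mathcal L\delta_iR^{-\gamma})^pR^{-\tau(\Gamma)/2}\big]^{2n}.$$
Now (3.7) yields (G2) at the new scale.

*Proof of (G1) and (G3).* These quantities do not contract, so we estimate their increments. Let $d$ be either $\langle G(z)\rangle$ or a diagram as in (G3). Neither depends on the normalising scale. Let $\xi$ be its value at $(\theta,0)$, with each parameter $z$ replaced by $z+t\omega(z)$.

Apply Lemma 5, by linearity, to $F=|d-\xi|^{2n}$ with $q=4n$. In the expansion of Lemma 3, keep each factor $d-\xi$ or $\overline{d-\xi}$ intact until it is touched by a leg of $\mathcal D^s$ or by a move. An untouched factor vanishes at $\sigma=t$. So only terms that touch all $2n$ factors contribute.

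For $d=\langle G\rangle$ this means $2s+x+2y\ge2n$. By (3.2), the terms with given $s,x,y$ are at most
$$R^{C(n+s+x+y)}\,\delta_\infty^s\,K'^{-2y}\,\varepsilon^{2n-2s+x-2y}.$$
Since $\delta_\infty$ and $K'^{-2}$ are at most $\varepsilon^6$, the total power of $\varepsilon$ is at least $3n+(2s+x+2y)/2$. Hence
$$\mathbb E_tF\le(R^C\varepsilon^{3/2})^{2n}.$$

For bubbles, let $u'$ factors be touched first by a split. Then $2s+x+2y+u'\ge2n$. A split bubble becomes two tadpoles, so $\tau(\Gamma^*)\ge2u'-2y$. There are fewer than $P_0$ chords. By (3.2) and (G2), these terms are at most
$$\mathcal L^{n+s+x+y}(R\delta_0)^s(4\varepsilon)^{x-2y}(R/K')^{2y}\,\delta_0^{2np}R^{-(u'-y)/10}.$$
Summing gives
$$\mathbb E_tF\le(\mathcal L\delta_0^pR^{-1/10})^{2n}.$$

By Markov's inequality, the increments are at most $\varepsilon/(4n)$ and $\frac12\delta_0^pR^{-1/11}$ respectively, outside events whose probability is smaller than any power of $1/N$. Both $d$ and $\xi$ are $N^C$-Lipschitz in the parameters, so a net makes these bounds uniform. Finally $|\omega(z+t\omega(z))-\omega(z)|\le Ct\ll\varepsilon/n$. This proves (G1) and (G3) at step $j+1$. ∎

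## 4. Universality in the microscopic large-$N$ limit

### 4.1 The starting scale

The design property is used only here.

**Lemma 7.** *Every fixed $\theta$ is $0$-good with probability $1-o(1)$ over $V_0,\dots,V_m$, uniformly in $\theta$.*

*Proof.* Put $\eta=\eta_0$, and let the parameters lie in $\mathbb B(\eta/2,2B\eta)$. It suffices to show that
$$|\mathbb Ed_\Gamma|\le(\mathcal L\eta^{1/8})^p\quad\text{for simple }\Gamma\text{ with }p\le P_{k_0},\qquad\mathbb E|\langle G\rangle-\omega|^{2n}\le(C\eta)^{2n}.\tag{4.1}$$
Applying the first bound to $|d_\Gamma|^{2n}$ and using (3.7) gives (G2) and (G3), since $\eta^{1/8}=\delta_0^{5/2}$. The second bound gives (G1) on a net, and hence everywhere.

*Haar unitaries.* First let the $V_i$ be Haar distributed. The fixed rotations can be absorbed, so we take $\theta=0$. Regarding $X$ as a vector in $\mathbb C^{N^2}$, we have
$$X(\theta)=e^{i\theta_mZ_m}\cdots e^{i\theta_1Z_1}X .$$
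The $Z_k$ are independent Haar conjugates of $Z$, and they are independent of $X$.

The matrix $X$ is a normalised Ginibre matrix. By the Marchenko-Pastur law and Gaussian concentration, $|\langle G\rangle-m_{\rm sc}|\le N^{-c}$ on the box, outside probability $e^{-N^c}$. This gives the second bound in (4.1), and also $\mathrm{Tr}\,\Omega\le CKn$.

Write each chord as an average over $k\le m$ minus an expectation over an independent copy of $W$. Call a chord *pure* if it touches no multivalent vertex.

Suppose first that at least half of the chords are not pure. Given $X$, the law of any $\theta$-derivative of $X$ is invariant under the unitary group fixing $X$. The derivative is therefore a bounded combination of $X$ and a uniform vector of norm $\sqrt N$ orthogonal to $X$. The latter is a normalised projection of a Ginibre matrix.

For the Hermitian block matrix $Q$ built from such a derivative, or from $W$, we obtain
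$$\|\Omega^{1/2}Q\Omega^{1/2}\|\le n^C\sqrt\eta,\qquad\|\Omega^{1/2}Q\Omega^{1/2}\|_2\le n^C\sqrt{K\eta},$$
in every moment norm of order at most $CP_{k_0}$. For the component along $X$ this follows from $\|\Omega H\|\le C\eta$. For the Gaussian component it follows from Chevet's inequality and concentration.

In each circle use two Hilbert-Schmidt norms, and operator norms for the remaining factors. In a one-vertex circle, the second Hilbert-Schmidt norm comes from the extra resolvent. Each vertex contributes $n^C\eta^{(v-1)/2}$. At least $p/2$ legs lie on multivalent vertices, so the first bound in (4.1) follows.

Now suppose at least half of the chords are pure. Call a pure chord *isolated* if no other chord has the same index $k$. The probability that fewer than $p/4$ chords are isolated is at most $2^p(p/m)^{p/8}$.

For an isolated chord we can integrate over $Z_k$ first. In vector notation,
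$$\mathbb E\,(Z_kX)(Z_kX)^\dagger=\frac{N^3-XX^\dagger}{N^4-1},\qquad\mathbb E\,Z_kX\otimes Z_kX=\frac{X\otimes X}{N^2+1}.$$
After subtracting the Ginibre covariance $1/N$, the chord contributes a factor $O(1/N)$.

All remaining derivatives of $X$ are uniform on the sphere of radius $\sqrt N$, so their operator norms are bounded in the required moments. Thus
$$|\mathbb Ed_\Gamma|\le\eta^{-Cp}\big[(p/m)^{p/8}+N^{-p/4}\big].$$
This is sufficient when $C_2$ is large.

*Designs.* For $\mathrm{Im}\,z>0$ write $G(z)=i\int_0^\infty e^{isz}e^{-isH}ds$. Cut the integral at $s_1=n^2P_{k_0}/\eta$, and replace $e^{-isH}$ by its Taylor polynomial of degree below $2r$, where $r=\lceil Cs_1\rceil$. The error is at most
$$Ne^{-\eta s_1/2}+s_1(s_1\|H\|)^{2r}/(2r)!\,.$$
Its moments are controlled by the polynomials $\mathrm{Tr}\,H^{2ri}$, whose Haar expectations are at most $NC^{ri}$.

All these polynomials, and those approximating (4.1), have degree at most $r'$, a power of $n$ that does not depend on $C_2$. They are invariant under a phase in $V_i$, so only monomials of degree $(k,k)$ matter. With the other unitaries fixed, their coefficients in $V_i$ have total size at most $N^{Cr'}$.

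Exchanging the $V_i$ one at a time therefore costs at most $(m+1)N^{Cr'}e^{-T^2}$. For large $C_2$ this is less than $N^{-CP_{k_0}}$, as is the approximation error in both models. So (4.1) holds for designs. ∎

### 4.2 Comparison at the last scale

Let $j_*$ be the last index with $N\eta_{j_*}\ge K_*$. Put $\eta=\eta_{j_*}$, so that $K=N\eta<RK_*$.

**Lemma 8.** *Let $\theta$ be $j_*$-good, and let $f\ge0$ be smooth, even and compactly supported. Then $F=\exp(-\mathrm{Tr}f(NH))$ satisfies*
$$|\mathbb E_tF-\mathbb E_0F|\le C_fK^C\delta_0=o(1).$$

*Proof.* We have $0\le F\le1$ and
$$\mathcal DF=F\Big(\tfrac12\sum_a\chi_a(\partial_a\mathrm{Tr}f(NH))^2-\mathcal D\,\mathrm{Tr}f(NH)\Big).$$
By the Helffer-Sjöstrand formula, $\mathrm{Tr}f(NH)$ is an integral of $\langle G(\zeta/N)\rangle$ over bounded $\zeta$. The weight can be chosen to vanish to any fixed order on the real axis.

So $\eta|\mathcal DF|$ is bounded by integrals of the moduli of one-chord diagrams, with parameters $z=\zeta/N$. Each has at most two slots, of the form $\eta G(z)$ or $(\eta G(z))^2$. Let $y$ be the smallest $|\mathrm{Im}\,\zeta|$ occurring in the diagram.

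Put $g=\eta G(i\eta_+)$ and $\nu=(z-i\eta_+)/\eta=O(1)$. The resolvent identity gives
$$\eta G(z)=g+\nu g^2+gUg,\qquad U=\nu^2\eta G(z),\qquad\|U\|_2\le C_f(K/y)\|g\|_2 .$$
Similarly, $(\eta G(z))^2$ is a polynomial in $g$ divisible by $g^2$, plus a term $gU'g$ with $\|U'\|_2\le C_f(K/y)^2\|g\|_2$.

Insert these decompositions, and apply Cauchy-Schwarz in the entries of $U$ and $U'$. Each term is bounded by
$$C_f(K/y)^C(1+\|g\|_2^2)\,d^{1/2},$$
where $d\ge0$ is a two-chord diagram whose resolvents are $g$ and $g^\dagger$.

Lemma 4, together with (G2) and Lemma 1, gives $\mathbb E_\lambda d\le n^C\delta_0^2$ and $\mathbb E_\lambda\|g\|_2^4\le CK^2$. Hence $t\,\mathbb E_\lambda|\mathcal DF|\le C_fK^C\delta_0$, and (3.1) gives the bound. It tends to zero because $b_4\gg b_3$. ∎

### 4.3 Proof of Theorem 2

Write the vector of angles as a sum of independent centred Gaussian vectors,
$$\theta=\theta^{(0)}+g_0+\dots+g_{j_*},$$
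where the components of $g_j$ have variance $8\eta_j/m$. This is possible because $8\sum_j\eta_j<1$.

By Lemma 7, $\theta^{(0)}$ is $0$-good with probability $1-o(1)$. By Proposition 6, applied fewer than $n$ times, the point $\theta^*=\theta-g_{j_*}$ is $j_*$-good with probability $1-o(1)$.

Condition on the $V_i$ and on such a $\theta^*$. By Lemma 8, the Laplace functional of the points $N^3\lambda_i$ agrees, up to $o(1)$, with that of the points $N^2\sigma_i^2$. Here the $\sigma_i$ are the singular values of $X(\theta^*)+\sqrt t\,W$. Appendix B shows, using only (G1), that these points converge to the Bessel process, uniformly in the conditioning.

This proves the convergence, both unconditionally and conditionally on the $V_i$. The Bessel process leaves $[0,x]$ empty with probability $e^{-x}$ [7], which gives the law of $\lambda_1$. ∎

## 5. Conclusions

The microscopic FTWL law, including its scale $N^{-3}$ and its constant, describes states that a quantum computer can prepare in polynomial time. Theorem 2 also covers random circuits over finite universal gate sets that form designs at polynomial depth [13, 14], provided that polynomially many rotations with small random angles are included.

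The exponent $C_1$ produced by the proof is very large. For a contiguous half of the ring, depth of order $n$ is necessary for full Schmidt rank, and it would be interesting to know whether it suffices for the Bessel law. We have not treated circuits without any continuous randomness, or the convergence of the moments of $\lambda_1$. The orthogonal and rectangular cases of [6] are further natural questions.

## Appendix A. Products of resolvents

Let $z_1,\dots,z_l$ lie in a box $\mathbb B=\mathbb B(y,w)$, at distance at least $\rho\eta$ from its boundary, where $\rho\eta\ge N^{-2}$ and $w\le1$. Put $f(x)=\prod_i\eta/(x-z_i)$. Then
$$f(H)=\frac1{2\pi i}\oint_{\partial\mathbb B}f(\zeta)G(\zeta)\,d\zeta .$$
On the contour, $|f(\zeta)|\le\rho^{1-l}\eta/|\zeta-z_1|$. So the slot $f(H)$ is an average of slots $\eta G(\zeta)$, with mass $Cn\rho^{1-l}$.

For a one-vertex circle we have $l\ge2$, and we need squared resolvents. Let $Q$ be the vertex, multiplied by $J$ if that factor is present. Since $Q$ anticommutes with $J$, the function $g(\zeta)=\mathrm{Tr}\,QG(\zeta)$ is even.

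Fold the lower contour onto the upper one. The residues of $f$ sum to zero, so we may subtract a constant from $g$. With $z'$ the one of $\pm z_1$ in the upper half-plane, this gives
$$\mathrm{Tr}\,Qf(H)=\frac1{2\pi i}\oint_{\rm upper}\big(f(\zeta)-f(-\zeta)\big)\big(g(\zeta)-g(z')\big)\,d\zeta .$$
The difference $g(\zeta)-g(z')$ is the integral of $\mathrm{Tr}\,QG^2$ along a segment in the box. On the contour,
$$|\zeta-z'|\le\big(1+2w/(\rho\eta)\big)\,|\pm\zeta-z_1|$$
for both signs. Hence the circle is an average of circles with slot $(\eta G(\zeta))^2$, with mass
$$Cn\rho^{2-l}\big(1+w/(\rho\eta)\big).$$

## Appendix B. Microscopic limit of the Wishart ensemble with a source

Let $X_0$ have singular values $s_l$ and satisfy (G1) at scale $\eta=t/8$, where $t\to0$ and $Nt\to\infty$. Put $a_l=Ns_l^2/t$. Let $x_i=N\sigma_i^2/t$, where the $\sigma_i$ are the singular values of $X_0+\sqrt t\,W$. By continuity we may take the $a_l$ distinct.

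The joint density of the $x_i$ is proportional to
$$\prod_{i<j}(x_j-x_i)\,\det[\varphi(a_l,x_i)],\qquad\varphi(a,x)=e^{-a-x}I_0(2\sqrt{ax});$$
see [23, 21]. The process is therefore determinantal, with kernel $\sum_l\varphi(a_l,x)M_l(y)$. The $M_l$ are the polynomials of degree below $N$ dual to the functions $\varphi(a_l,\cdot)$.

The Laguerre polynomials satisfy
$$\int_0^\infty\varphi(a,y)(-1)^kk!L_k(y)\,dy=a^k,\qquad(-1)^kk!L_k(y)=\int_0^\infty e^{y-u}J_0(2\sqrt{uy})(-u)^k\,du .$$
So $M_l$ is obtained by inserting the $l$-th Lagrange polynomial, evaluated at $-u$, into the last integral. Put $\Phi(v)=e^v\prod_l(a_l-v)$. Up to the irrelevant factor $e^{y-x}$, the kernel is
$$-\int_0^\infty du\,J_0(2\sqrt{uy})\oint\frac{dv}{2\pi i}\,\frac{I_0(2\sqrt{vx})}{u+v}\,\frac{\Phi(-u)}{\Phi(v)},\tag{B.1}$$
where the contour encloses the $a_l$ but not $-u$.

Define $u_*$ by $\sum_l(u_*+a_l)^{-1}=1$. With $u_*=Nr^2/t$, this equation reads $r=t\,\mathrm{Im}\langle G(ir)\rangle$. By (G1), $u_*=Nt(1+o(1))$.

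(G1) also gives $\#\{s_l\le r\}\le4Nr$ for $r\ge t$. A dyadic sum shows that the $s_l>Ct$ contribute at most $16/C$ to $\mathrm{Im}\langle G(it)\rangle$. So at least $cu_*$ of the weights $\omega_l=u_*/(u_*+a_l)$ exceed $c$. Note also that $\omega_l\le1$ and $\sum_l\omega_l=u_*$.

Deform the contour to $v=-u_*(1-\zeta)$, with $\zeta=re^{\pm i\pi/3}$ and $r\ge0$. The pole $v=-u$ is crossed when $u<u_*$. It contributes
$$\int_0^{u_*}J_0(2\sqrt{ux})J_0(2\sqrt{uy})\,du .\tag{B.2}$$
In the remaining integral write $u=u_*(1+\alpha)$, with $\alpha\ge-1$. Then
$$\frac{\Phi(-u)}{\Phi(v)}=\prod_l\frac{(1+\omega_l\alpha)e^{-\omega_l\alpha}}{(1-\omega_l\zeta)e^{\omega_l\zeta}} .$$
Each numerator lies in $[0,1]$. Each denominator has modulus at least one, because
$$\log|(1-\zeta)e^\zeta|=\tfrac12\log(1-r+r^2)+\tfrac r2\ge c\min(r^2,r).$$
Using the weights that exceed $c$, the ratio is at most
$$\exp\big[-cu_*\big(\min(\alpha^2,|\alpha|)+\min(r^2,r)\big)\big].$$

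For bounded $u_*x$ and $u_*y$ we have $|J_0|\le1$ and $|I_0|\le e^{C\sqrt{1+r}}$. The singularity $1/|\alpha+\zeta|$ is locally integrable in $(\alpha,r)$. By dominated convergence, the remaining integral in (B.1) is $o(u_*)$.

Thus, by (B.2), the kernel of the points $u_*x_i$ converges to (1.1), locally uniformly. Since $u_*x_i=(1+o(1))N^2\sigma_i^2$, the points $N^2\sigma_i^2$ converge to the Bessel process. All error terms are uniform over $X_0$ satisfying (G1).
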